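\documentclass{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Contents}[Theorem]{Contents}
\newtheorem{NotDef}[Theorem]{Notation/Definition}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Db}{\mathrm D^b}
\newcommand{\Kb}{\mathrm K^b}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
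\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fg}{\mathfrak g}
\newcommand{\loc}[1]{\langle #1\rangle}
\newcommand{\rf}[1]{{\bf\ref{#1}}}

\begin{document}

\title[Brou\'e's conjecture implies Rickard's conjecture]
{Brou\'e's abelian defect group conjecture implies Rickard's splendid
equivalence conjecture for odd primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brou\'e conjectured that a $p$-block with an abelian defect group is derived
equivalent to its Brauer correspondent, and Rickard conjectured that the
equivalence can be chosen splendid. We prove that for odd $p$ the two
conjectures are equivalent, block by block, and that it suffices to have a
derived equivalence over the residue field. More precisely, every two-sided
tilting complex between such a block and its Brauer correspondent becomes a
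splendid Rickard complex after composition with a Morita self-equivalence. The
analogous statement holds for stable equivalences of Morita type. The proof does
not use the classification of finite simple groups.
\end{abstract}

\maketitle

\section{Introduction and notation}\label{intro}

Let $\cO$ be a complete discrete valuation ring of characteristic $0$ whose
residue field $k$ is algebraically closed of characteristic $p$. The following
two conjectures are central to block theory. The terminology is recalled in
\rf{notation}.

\begin{Conjecture}[Brou\'e \cite{Broue}]\label{ADGC}
A block algebra of $\cO G$ with an abelian defect group $P$ is derived equivalent
to its Brauer correspondent in $\cO N_G(P)$.
\end{Conjecture}

\begin{Conjecture}[Rickard \cite{Rickard1996}]\label{splendid}
These two block algebras are splendidly Rickard equivalent.
\end{Conjecture}

Conjecture \rf{splendid} asks for much more. A splendid equivalence over $k$
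lifts to $\cO$, induces derived equivalences between the blocks of the
centralisers of all subgroups of $P$, and gives an isotypy. It is also the form
that inductive arguments need, see \cite{Rouquier}. An equivalence of abstract
$k$-algebras has no evident relation to the subgroups of $G$.

The passage from \rf{ADGC} to \rf{splendid} has therefore been made separately in
each case. Koshitani, M\"uller and Noeske \cite{KMN} treat the faithful $3$-block
of $2.{\sf HS}$ of defect two by comparing it with the principal block of
$\mathfrak A_8$. They point out that a Morita equivalence would only give
\rf{ADGC}, and they use an embedding $\mathfrak A_8\leqslant 2.{\sf HS}$ to reach
\rf{splendid}. For the double covers of the symmetric groups, \rf{ADGC} was proved
over $k$ in \cite{BK,ELV,KL1}, and the version over $\cO$ was left open in
\cite{KL2}. General criteria for splendidness assume information on vertices and
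sources, see for instance \cite{Huang}. Our main result needs no such information.

\begin{Theorem}\label{Main}
Let $p$ be odd, and let $b$ be a block of a finite group $G$ with an abelian
defect group. If $b$ and its Brauer correspondent are derived equivalent over $k$,
then they are splendidly Rickard equivalent over $\cO$. In particular,
\rf{ADGC} holds for $b$ if and only if \rf{splendid} does.
\end{Theorem}

\begin{Corollary}\label{Cor}
Let $p$ be odd.
\begin{enumerate}
\item[(i)] Under the hypothesis of \rf{Main}, the block $b$ is isotypic to its
Brauer correspondent, and \rf{splendid} holds for the block $f$ of $C_G(Q)$ for
every $b$-Brauer pair $(Q,f)$.
\item[(ii)] Conjecture \rf{splendid} holds for all $p$-blocks with abelian defect
groups of the double covers of the symmetric and alternating groups.
\end{enumerate}
\end{Corollary}

We deduce \rf{Main} from a description of all the equivalences. Here $A$ is the
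block algebra over $k$, and $B$ is the Fong--Reynolds correspondent of its Brauer
correspondent.

\begin{Theorem}\label{Precise}
Let $p$ be odd, and let $A$ have an abelian defect group $P\neq1$.
\begin{enumerate}
\item[(i)] Every two-sided tilting complex of $(A,B)$-bimodules is isomorphic in
the derived category to $Z\otimes_BL$, where $Z$ is a splendid Rickard complex
and $L$ is an invertible $(B,B)$-bimodule.
\item[(ii)] Every $(A,B)$-bimodule inducing a stable equivalence of Morita type
is isomorphic in the stable category of bimodules to $Z\otimes_BL$, where $Z$ is
a splendid complex inducing a stable equivalence and $L$ is invertible.
\end{enumerate}
In both cases $Z(\Delta Q)$ is homotopy equivalent to a Rickard complex of
$(A_Q,B_Q)$-bimodules whenever $1\neq Q\leqslant P$.
\end{Theorem}

Our strategy is to study the image $Y$ of the simple $B$-modules through the
algebra $\Ext^*(Y,Y)$. Its ring-theoretic properties force $Y$, near any point of
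the variety of an elementary abelian subgroup $R$, to be inflated from a complex
$Y\loc R$ for $C_G(R)/R$ with the same properties. This takes the place of a
Brauer construction, which is not available for $Y$. We then build $Z$ by
descending through the subgroups of $P$. At each subgroup $Q$ the part already
built gives a stable equivalence, and $Y\loc Q$ lifts it to a derived equivalence.

\begin{Remark}\label{remarks}
(a) We do not prove \rf{ADGC} itself, and we do not treat $p=2$. We use that
$H^*(P,k)$ is the tensor product of a polynomial algebra and an exterior algebra,
both on as many generators as the rank of $P$.

(b) The factor $L$ cannot be omitted. Already for $G=P$, most automorphisms of
$kP$ do not lift to $\cO P$.

(c) The closest earlier result known to us is due to Carlson and Rouquier
\cite{CR}. They describe the stable self-equivalences of Morita type of
$k[P\rtimes E]$ for $P$ abelian and $E$ cyclic, acting freely. Part (ii) of
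\rf{Precise} allows any inertial quotient and any block.

(d) Several methods are borrowed. Building a splendid complex from local
equivalences is Rouquier's gluing programme \cite{Rouquier}. Lifting a stable
equivalence through the images of the simple modules is due to Okuyama
\cite{Okuyama} and Rickard \cite{Rickard2002}. Lemma \rf{split} is a variant of the
splitting theorem of Koshitani and K\"ulshammer \cite{KK}. The proof of
\rf{generic} is in the spirit of Carlson's characterisation of endotrivial
modules \cite{Carlson}, and $Y\loc R$ is an analogue of Dade's slash construction.
\end{Remark}

\begin{Contents}
In \S\ref{prel} we collect the tools. In \S\ref{adm} we define admissible
complexes and determine their generic structure. In \S\ref{local} we construct
$Y\loc Q$. In \S\ref{images} we show that an admissible complex with the right
local behaviour consists of the images of the simple modules. In \S\ref{glue} we
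carry out one gluing step, and in \S\ref{proof} we prove the main results.
\end{Contents}

\begin{NotDef}\label{notation}
(a) From now on $p$ is odd. Unless stated otherwise, modules are
finite-dimensional left modules over $k$-algebras, and complexes are bounded. We
write $X^*$ for the $k$-dual and $\simeq$ for homotopy equivalence. A complex of
projective modules is called \emph{perfect}. For an object $X$ of a derived
category we put $\Gamma(X)=\Ext^*(X,X)=\bigoplus_n\Hom(X,X[n])$. We refer to
\cite{LinckelmannBook} for block theory and to \cite{Benson} for varieties.

(b) Let $A=kGb$ be a block algebra with an abelian defect group $P$ of rank $r$,
and let $(P,e)$ be a maximal Brauer pair. Put $H=N_G(P,e)$, $B=kHe$ and
$E=H/C_G(P)$. Then $B$ is splendidly Morita equivalent to the Brauer correspondent
of $A$, and is a matrix algebra over a twisted group algebra
$k_\alpha[P\rtimes E]$ by \cite{Kuelshammer}. For $Q\leqslant P$ let
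$(Q,e_Q)\leqslant(P,e)$, and put
\[
G_Q=C_G(Q),\quad H_Q=C_H(Q),\quad E_Q=C_E(Q),\quad A_Q=kG_Qe_Q,\quad B_Q=kH_Qe .
\]
Let $\bar A_Q$ and $\bar B_Q$ be the dominated blocks of $G_Q/Q$ and $H_Q/Q$. They
have defect group $P/Q$ and inertial quotient $E_Q$. Inflation is usually omitted
from the notation.

(c) A complex $Z$ of $(A,B)$-bimodules is \emph{splendid} if its terms are
relatively $\Delta P$-projective $p$-permutation $k[G\times H]$-modules. It is a
\emph{Rickard complex} if its terms are projective on both sides and the unit
$B\to Z^*\otimes_AZ$ and counit $Z\otimes_BZ^*\to A$ are homotopy equivalences.
It \emph{induces a stable equivalence} if their cones are homotopy equivalent to
perfect complexes. The Brauer construction at a $p$-subgroup $S$ is $Z(S)$.
\end{NotDef}

\section{Preliminaries}\label{prel}

\begin{Notation}\label{varieties}
Let $\cH(G)$ be the even part of $H^*(G,k)$ and $V_G$ its variety. For
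$X,Y\in\Db(kG)$ the graded $\cH(G)$-module $\Ext^*(X,Y)$ is finitely generated. A
point of the variety of a subgroup and its image in $V_G$ have the same name. For
$R$ elementary abelian, $V_R^\circ$ is the set of points of $V_R$ that come from
no proper subgroup. By Quillen's theorem each point of $V_G$ comes from a pair
$(R,\lambda)$ with $\lambda\in V_R^\circ$, unique up to conjugacy. No non-trivial
automorphism of $R$ fixes $\lambda$.

We say that $X$ \emph{vanishes at} $\lambda$ if $\Gamma(X)_\lambda=0$. For
$\lambda\in V_R$ this depends only on the restriction of $X$ to $R$. If $R$ is
central and $\lambda\in V_R^\circ$, then every complex induced from a subgroup not
containing $R$ vanishes at $\lambda$.

Let $\cD_\lambda$ be the Verdier quotient of $\Db(kG)$ by the complexes that vanish
at $\lambda$. Its graded morphism spaces are obtained from $\Ext^*$ by inverting
the homogeneous elements of $\cH(G)$ that are non-zero at $\lambda$. We write
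$X\prec_\lambda Y$ if in $\cD_\lambda$ the object $X$ is a summand of a finite sum
of shifts of $Y$. We write $X\sim_\lambda Y$ if also $Y\prec_\lambda X$. These are
open conditions on $\lambda$. They are preserved by exact functors that preserve
vanishing, in particular by restriction and inflation.
\end{Notation}

\begin{Lemma}\label{quillen}
Let $R\leqslant G$ be elementary abelian, $\lambda\in V_R^\circ$, $C=C_G(R)$ and
$X,Y\in\Db(kG)$.
\begin{enumerate}
\item[(i)] Restriction induces an isomorphism between the completions at $\lambda$
of $\Ext^*_G(X,Y)$ and $\Ext^*_C(X,Y)$.
\item[(ii)] An element $z\in Z(kG)$ acts on $X{\downarrow}_C\in\cD_\lambda$ as
$\Br_R(z)$ does. In particular, if $X\in\Db(A)$ and $f$ is a block of $C$ with
$\Br_R(b)f=0$, then $fX$ vanishes at $\lambda$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) For $K\leqslant G$ let $M(K)$ be the completion of the $\cH(G)$-module
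$\Ext_K^*(X,Y)$ at $\lambda$. It is a direct sum of components indexed by the
points of $V_K$ over $\lambda$. Let $\xi$ lie in the $\lambda$-component of $M(C)$,
and apply Mackey's formula to $\res\tr\xi$. The term for $x\in G$ contributes to
the $\lambda$-component only if a point of $V_{C\cap{}^xC}$ lies over both
$\lambda\in V_C$ and ${}^x\lambda\in V_{{}^xC}$. Since $R$ is central in $C$, this
forces $(R,\lambda)={}^x(R,\lambda)$, so $x\in C$. Hence the $\lambda$-component of
$\res\tr\xi$ is $\xi$, which gives surjectivity.

Apply this with $X=Y=k$ to the idempotent $\varepsilon$ of the
$\lambda$-component. It shows that $\tr\varepsilon$ is a unit. Injectivity now
follows from $\tr(\varepsilon\cdot\res\xi)=\tr(\varepsilon)\xi$.

(ii) The element $z-\Br_R(z)$ is a linear combination of relative traces from
subgroups of $C$ that do not contain $R$. Each of them acts through a complex
induced from such a subgroup.
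\end{proof}

\begin{Remark}\label{koszul}
Let $\Lambda=k[x_1,\dots,x_m]/(x_1^{n_1},\dots,x_m^{n_m})$, where the $n_j>1$ are
powers of $p$, and let $K$ be the Koszul complex of $x_1,\dots,x_m$, a dg
$\Lambda$-algebra. Then $\Ext^*_K(k,k)=k[u_1,\dots,u_m]$, and
$\Ext^*_\Lambda(k,k)$ is the tensor product of this ring and an exterior algebra
on $m$ generators. For a dg $K$-module $M$ with finite-dimensional homology we have
\begin{equation}\label{eq:koszul}
\Ext^*_\Lambda(k,k)\otimes_{k[u]}\Ext^*_K(k,M)\cong\Ext^*_\Lambda(k,M).
\end{equation}
Indeed, both sides are cohomological in $M$, and they agree for $M=k$.

If $\Lambda$ is a central subalgebra of a block and each $x_j$ acts as zero on
$X\in\cD_\lambda$, then $X\prec_\lambda K\otimes_\Lambda X$. This is seen by forming
the cones of the $x_j$ one at a time.
\end{Remark}

\begin{Lemma}[Puig, Watanabe]\label{split}
Let $R\leqslant P$ be elementary abelian of rank $m$. Then $A_R$ has a source algebra
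of the form $\Lambda\otimes D$, with $\Lambda$ as in \rf{koszul}, such that the
elements $(1+x_j)^{n_j/p}$ form a basis of the central subgroup $R$. Hence
$\bar A_R$ is Morita equivalent to $\bar\Lambda\otimes D$, where
$\bar\Lambda=\Lambda/(x_j^{n_j/p})_j$.
\end{Lemma}

\begin{proof}
We have $P=[P,E_R]\times P_0$ with $P_0=C_P(E_R)\geqslant R$. Choose a direct factor
$P_1$ of $P_0$ with $\Omega_1(P_1)=R$, and a basis $g_1,\dots,g_m$ of $P_1$ with
orders $n_1,\dots,n_m$. By Puig's theorem on hyperfocal subalgebras \cite{Puig2000},
a source algebra of $A_R$ is graded by $P/[P,E_R]$, each element of $P$ having its
own class as degree. Project this to a grading by $P_1$, and let $D$ be the
identity component.

By \cite[Theorem 2]{Watanabe}, see also \cite[proof of Theorem 1]{KS}, the Brauer
homomorphism induces an isomorphism $Z(A_R)\to Z(A_{P_0})$. Let $z_j$ be the
preimage of $g_je_{P_0}$. The Brauer homomorphism of the source algebra respects
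the grading, so the component of $z_j$ of degree $g_j$ has the same image as $z_j$.
Thus $z_j$ is homogeneous of degree $g_j$. By injectivity
$z_j^{n_j/p}=g_j^{n_j/p}e_R$. Now put $x_j=z_j-1$.
\end{proof}

A \emph{simple-minded collection} in a derived category is a finite family $(Y_i)$
that generates it and satisfies $\Hom(Y_i,Y_j[n])=0$ for $n<0$ and
$\dim\Hom(Y_i,Y_j)=\delta_{ij}$.

\begin{Lemma}[Rickard]\label{smc}
Let $D$ be an indecomposable symmetric algebra.
\begin{enumerate}
\item[(i)] Every simple-minded collection in $\Db(D)$ is the image of the simple
modules of some algebra under a derived equivalence.
\item[(ii)] If such a collection consists of shifted simple modules, then all the
shifts are equal.
\item[(iii)] If $\Lambda$ is local, commutative and symmetric, then every
simple-minded collection in $\Db(\Lambda\otimes D)$ has the form $(k\otimes U_i)$
with $U_i\in\Db(D)$.
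\end{enumerate}
\end{Lemma}

\begin{proof}
(i) is \cite[Theorem 5.1]{Rickard2002}. For (ii), the shifts are monotone along the
arrows of the quiver of $D$, and this quiver is strongly connected.

For (iii), let $T=\bigoplus T_i$ be the tilting complex given by (i). The collection
is characterised by $\dim\Hom(T_i,Y_j[n])=\delta_{ij}\delta_{n0}$. By base change
$k\otimes_\Lambda T$ has no positive self-extensions. As $D$ is symmetric it has no
negative ones either, so it is a tilting complex. Its endomorphism ring is a
quotient of $\End(T)$ by a nilpotent ideal. Let $(U_i)$ be the corresponding
collection in $\Db(D)$. By adjunction the $k\otimes U_i$ satisfy the above
characterisation.
\end{proof}

\begin{Lemma}\label{minimal}
Let $S$ be a $p$-subgroup of a finite group $F$. Consider the $p$-permutation
$kF$-modules all of whose vertices contain at most one conjugate of $S$. Let $\cB$
consist of those $M$ with $M(S)=0$ {\rm(}respectively, with $M(S)$ projective over
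$N_F(S)/S${\rm)}. Let $W$ be a complex of such modules and $U$ such a module.
Suppose that $W(S)\simeq U(S)$ {\rm(}respectively, that they are isomorphic in the
homotopy category modulo perfect complexes{\rm)}.

Then $W\cong U$ in the Verdier quotient of the homotopy category by $\Kb(\cB)$.
Every endomorphism of $U$ in this quotient comes from a module endomorphism.
\end{Lemma}

\begin{proof}
By the Green correspondence, $M\mapsto M(S)$ takes non-isomorphic indecomposable
modules with $M(S)\ne0$ to non-isomorphic indecomposable modules, and takes radical
maps to radical maps. We may assume that $W$ is minimal, that is, its differentials
are radical. Then $W(S)$ is minimal, and stays so modulo the maps that factor
through projective modules. Homotopy equivalent minimal complexes are isomorphic.
Hence $W^n\in\cB$ for $n\neq0$, and $W^0$ agrees with $U$ up to summands in $\cB$.
The brutal truncations give the isomorphism.

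An endomorphism of $U$ in the quotient is represented by a chain map from $U$ to
the cone of a map $W'\to U$ with $W'\in\Kb(\cB)$. It differs from a map into $U$ by
a map that factors through a truncation of $W'[1]$.
\end{proof}

We also use the following fact of Bouc \cite{Bouc}. A complex of $p$-permutation
modules whose Brauer constructions at all non-trivial $p$-subgroups are
contractible is homotopy equivalent to a perfect complex.

\section{Admissible complexes}\label{adm}

\begin{NotDef}\label{type}
Let $\Gamma$ be a graded $k$-algebra that is finite over a central subalgebra
generated by finitely many elements of positive even degree. Let $\fn$ be its
largest nilpotent ideal, $\Sigma=\Gamma/\fn$, and $\mathfrak Z$ the even part of the
centre of $\Sigma$. We say that $\Gamma$ is \emph{of type $r$} if the following hold.
\begin{enumerate}
\item[(T1)] $\Sigma$ is Cohen--Macaulay of pure dimension $r$ and has global
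dimension $r$.
\item[(T2)] Each $\fn^j/\fn^{j+1}$ is projective over $\Sigma$ on both sides and is
centralised by $\mathfrak Z$. At each minimal prime of $\mathfrak Z$ its length is
$\binom rj$ times that of $\Sigma$.
\item[(T3)] The $\Sigma$-bimodule $\fn^r$ is invertible, and a tensor power of it
with exponent prime to $p$ is generated by elements that commute with $\Sigma$.
\end{enumerate}
These conditions do not depend on the central subalgebra and are invariant under
graded Morita equivalence. They can be imposed at a point of the spectrum, and
there they can be tested on the completion; nilradicals commute with completion
because affine algebras are excellent. The set where they hold is open and
conical. So they hold everywhere if they hold at the origin.

Let $P_1$ be an abelian $p$-group of rank $m$ and $\lambda\in V_{P_1}$. Then
\begin{equation}\label{eq:type}
H^*(P_1,k)\otimes\Gamma\ \text{is of type $r+m$ at $(\lambda,0)$}
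\iff \Gamma\ \text{is of type $r$}.
\end{equation}
Indeed, tensoring adjoins $m$ polynomial variables to $\Sigma$, and tensors
$\bigoplus_j\fn^j/\fn^{j+1}$ with an exterior algebra on $m$ generators. The signs
that occur disappear on doubling the exponent in (T3).
\end{NotDef}

\begin{NotDef}\label{admissible}
Fix a primitive idempotent $i$ of $kC_G(P)e$. For $X\in\Db(A)$ let
$\delta(X)\in k$ be the Euler characteristic of $iX$. Relative traces have trace
zero on $X$. So $\delta(X)$ is also the Euler characteristic, modulo $p$, of the
corresponding complex over a source algebra, and $\delta(e_QX)=\delta(X)$ for all
$Q\leqslant P$. The function $\delta$ is non-zero, as a source algebra has
dimension $|P|$ times a number prime to $p$. If $\delta(X)\ne0$, then $X$ vanishes
at no point of $V_P$.

We call $Y\in\Db(A)$ \emph{admissible} if
\begin{enumerate}
\item[(A1)] $\Gamma(Y)$ is of type $r$;
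\item[(A2)] $Y$ generates $\Db(A)$ as a thick subcategory;
\item[(A3)] $\delta(Y')\neq0$ for some direct summand $Y'$ of $Y$.
\end{enumerate}
We call $Y$ \emph{stably admissible} if (A1) holds away from the origin, (A2) holds
for $Y\oplus A$, and (A3) holds.
\end{NotDef}

\begin{Lemma}\label{example}
The image $Y$ of $B/J(B)$ under a derived equivalence $\Db(B)\to\Db(A)$ is
admissible. If $P\neq1$, its image under a stable equivalence of Morita type is
stably admissible.
\end{Lemma}

\begin{proof}
Write $H^*(P,k)=S\otimes\bigwedge W$, where $W=H^1(P,k)$ and $S$ is an $E$-stable
polynomial subalgebra. The algebra $\Gamma(B/J(B))$ is Morita equivalent to the
twisted skew group algebra $(S\otimes\bigwedge W)\rtimes_\alpha E$. This is of type
$r$, because $E$ is a $p'$-group acting faithfully on $S$. A stable equivalence of
Morita type preserves $\Gamma$ in positive degrees. Finally, the summands of $Y$
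(together with the projective modules in the stable case) generate the
Grothendieck group of $A$, and $\delta$ vanishes on projective modules if $P\ne1$.
\end{proof}

Let $\Omega=\Omega_1(P)$, so that $V_\Omega=V_P$. As $E_\Omega=1$, the block
$A_\Omega$ is nilpotent; let $\mathsf S$ be its simple module. We call $X\in\Db(A)$
\emph{generically simple} if $e_\Omega X\prec_\mu\mathsf S$ for general
$\mu\in V_P$. Let $\mult(X,X')$ be the coefficient of $(1-t)^{-r}$ in the Hilbert
series of $\Ext^*(X,X')$. It is proportional to the length of $\Ext^*(X,X')$ at the
generic point of the image of $V_P$.

\begin{Lemma}\label{generic}
Let $P\neq1$ and $X,X'\in\Db(A)$.
\begin{enumerate}
\item[(i)] If $X$ satisfies {\rm(A3)}, and $\Gamma(X)$ satisfies {\rm(T2)} outside a
closed set of dimension less than $r$, then $X$ is generically simple.
\item[(ii)] If $X$ and $X'$ are generically simple, then
\[\mult(X,X')^2=\mult(X,X)\mult(X',X'),\]
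and $J(Z(A))$ acts as zero on $X\in\cD_\mu$ for general $\mu\in V_P$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) By \rf{quillen} the hypotheses pass to $e_\Omega X$. By \cite{Puig1988} a source
algebra of $A_\Omega$ is $\End_k(V)\otimes kP$, with $\dim V$ prime to $p$. So they
pass to the corresponding $N\in\Db(kP)$, and we must show that $N\prec_\mu k$ for
general $\mu$.

We work in the idempotent completion of the quotient of $\Db(kP)$ by the complexes
whose support is a proper subset of $V_P$. This is a rigid tensor category,
generated by its unit $k$. The graded endomorphism ring $\mathsf H$ of $k$ is graded
local, of dimension $2^r$ over a graded field $\mathsf K$. A tensor product of
non-zero objects is non-zero, so there is a non-zero graded morphism between any
two non-zero objects.

By (T2), a central idempotent of $\Gamma(N)/\fn$ of degree zero commutes with all
the layers $\fn^j/\fn^{j+1}$. It therefore lifts to a central idempotent of
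$\Gamma(N)$, and so is trivial. Hence $\Gamma(N)/\fn$ is graded simple, and $N$ is a
sum of shifts of one indecomposable object $T$. Let $f$ be the $\mathsf K$-dimension
of the residue algebra of $\Gamma(T)$. By (T2) we have
$\dim_{\mathsf K}\Gamma(T)=2^rf$.

By (A3), $N$ has a summand $N'\in\Db(kP)$ with $\dim N'\neq0$ in $k$. So the
categorical dimension of $T$ is a unit. Consider the form
$(a,a')\mapsto\tr(aa')$ on $\Gamma(T)$, with values in the residue field of
$\mathsf H$. Its radical is a proper graded one-sided ideal of a graded local
ring, so its rank is at least $f$. This form is the composition pairing between
morphisms $k\to T\otimes T^*$ and $T\otimes T^*\to k$. Hence $f$ shifted copies of
$k$ split off from $T\otimes T^*$. They account for all of its cohomology
$\Gamma(T)$, so the complement is zero.

It follows that $N'\otimes N'^*$ is a sum of shifts of $k$. Each $g\in P$ acts as an
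endomorphism of every complex of $kP$-modules, and we get
$g_{N'}\otimes g_{N'^*}=1$. Take the partial trace over $N'^*$. The trace of $g$ on
$N'^*$ is computed in $\Db(kP)$ and equals $\dim N'$. Thus $g_{N'}=1$, and $P$ acts
trivially on $T$ and on $N$.

By \rf{koszul} with $\Lambda=kP$, the object $N$ is a summand of $K\otimes_{kP}N$. By
\eqref{eq:koszul} the cohomology of the latter is free over $\mathsf H$. So it is a
sum of shifts of $k$, and hence so is $N$.

(ii) The blocks $f$ of $G_\Omega$ with $\Br_\Omega(b)f\neq0$ are conjugate to
$e_\Omega$. At a general point each $fX$ is therefore a sum of the same number
$a(X)$ of shifts of the simple module of $f$. By \rf{quillen}(i), $\mult(X,X')$ is a
fixed multiple of $a(X)a(X')$. The last assertion follows from \rf{quillen}, since
nilpotent central elements annihilate simple modules.
\end{proof}

\section{Local structure of admissible complexes}\label{local}

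\begin{Proposition}\label{slash}
Let $Y\in\Db(A)$ be stably admissible, and let $1\neq R\leqslant P$ be elementary
abelian. Then there is an admissible complex $Y\loc R\in\Db(\bar A_R)$ such that
\[ e_RY\sim_\lambda Y\loc R\qquad\text{for all }\lambda\in V_R^\circ .\]
\end{Proposition}

\begin{proof}
Fix $\lambda\in V_R^\circ$ and put $X=e_RY$. We regard $X$ as a complex over the
algebra $\Lambda\otimes D$ of \rf{split}. Let $\fg\subset\cH(G_R)$ be the prime ideal
of the image of $V_P$. The complex $X$ satisfies (A3), so $\fg$ defines its
support. By \rf{quillen}(i), $\Gamma(X)$ is of type $r$ at $\lambda$. Hence
$\Gamma(X)_\lambda$ is Cohen--Macaulay with $\fg$ as its only associated prime, and
(T2) holds at $\fg$.

\smallskip
\emph{Step 1: twists of $X$.}
For $c\in(k^\times)^m$ let $X_c$ be the twist of $X$ by the automorphism
$x_j\mapsto c_jx_j$. Twisting changes neither $\Gamma$ nor $\delta$. So every $X_c$
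is generically simple by \rf{generic}(i). By \rf{generic}(ii) the length of
$\Ext^*(X,X_c)_\fg$ is independent of $c$. Also each $x_j$ is zero in
$\Gamma(X)_\fg$, hence in $\Gamma(X)_\lambda$.

\smallskip
\emph{Step 2: $X\prec_\lambda X'$ for a complex $X'$ of $\mathbb Z^m$-graded modules.}
Here $x_j$ has the $j$-th unit vector as its weight, and $D$ has weight zero. For
$0\leqslant j\leqslant m$ let $\mathcal X_j(c)=X\otimes k[t_1^{\pm1},\dots,t_j^{\pm1}]$,
where $x_l$ acts as $x_l\otimes t_l$ for $l\leqslant j$ and as $c_lx_l$ for $l>j$. By
Evens' theorem $M_j(c)=\Ext^*(X,\mathcal X_j(c))$ is finitely generated over
$\cH_j=\cH(G_R)[t_1^{\pm1},\dots,t_j^{\pm1}]$. There are exact sequences
\begin{equation}\label{eq:family}
0\to M_j(c)/(t_j-c_j)M_j(c)\to M_{j-1}(c)\to\ker(t_j-c_j\mid M_j(c))\to0 .
\end{equation}
Let $\rho_j(c)$ be the length of $M_j(c)$ at $\fg\cH_j$. Let $\tau_j(c)$ be the length
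of the kernel in \eqref{eq:family} at $\fg\cH_{j-1}$. At that prime the length of the
cokernel of $t_j-c_j$ exceeds the length of its kernel by $\rho_j(c)$. So
\[\rho_{j-1}(c)=\rho_j(c)+2\tau_j(c).\]
Now $M_j(c)$ does not depend on $c_j$, and $\tau_j(c)=0$ for all but finitely many
$c_j$. By Step 1, $\rho_0$ is constant. It follows by induction that all $\rho_j$ are
constant and all $\tau_j$ vanish.

Take $c=(1,\dots,1)$ and localise at $\lambda$ and $t_1=\dots=t_m=1$. Suppose that
$M_{j-1}$ is Cohen--Macaulay with only associated prime $\fg\cH_{j-1}$, as is true for
$j=1$. Let $T\subseteq M_j$ be the submodule of elements killed by a power of $t_j-1$.
Then $T/(t_j-1)T$ embeds in $M_{j-1}$. If $T\neq0$, it is therefore non-zero at
$\fg\cH_{j-1}$, contradicting $\tau_j=0$. So $t_j-1$ is regular on $M_j$, with quotient
$M_{j-1}$, and the induction continues.

Thus $M_m\to M_0=\Gamma(X)$ is surjective at $\lambda$. So for some homogeneous
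$\zeta\in\cH(G_R)$ with $\zeta(\lambda)\ne0$, the map $\zeta\cdot\mathrm{id}_X$ factors
through a shift of $\mathcal X_m$. The complex $\mathcal X_m$ is the filtered union of
its finite-dimensional graded subcomplexes, so the map factors through one of them.

\smallskip
\emph{Step 3: $X\prec_\lambda k\otimes U$ for some $U\in\Db(D)$.}
By Steps 1 and 2 and \rf{koszul} we have
$X\prec_\lambda K\otimes_\Lambda X\prec_\lambda M$, where $M=K\otimes_\Lambda X'$. The
weight spaces $C_w$ of $\mathrm{RHom}_K(k,M)$ are objects of $\Db(D)$. Their total
homology is a finitely generated multigraded $k[u]$-module, and $u_j$ has weight
$-n_j$ times the $j$-th unit vector.

Let $F$ be a box of representatives of $\mathbb Z^m$ modulo these weights, chosen so
far out that inverting $u_1\cdots u_m$ does not change the homology in the weights
$w\in F$. Put $U=\bigoplus_{w\in F}C_w$. The evaluation map $k\otimes U\to M$ induces
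an isomorphism on $\Ext_K^*(k,-)[(u_1\cdots u_m)^{-1}]$. By \eqref{eq:koszul} the same
is true over $\Lambda$. The variety of $\Lambda$ is $V_R$, with coordinates $u_j$, and
the hyperplanes $u_j=0$ come from proper subgroups of $R$. So all $u_j(\lambda)$ are
non-zero, and the cone of the evaluation map vanishes at $\lambda$.

\smallskip
\emph{Step 4: the choice of $U$.}
For any $U\in\Db(D)$ we have $\Gamma(k\otimes U)=\Ext^*_\Lambda(k,k)\otimes\Gamma(U)$.
The algebra $\Gamma(U)$ is a quotient of the corresponding algebra over
$\bar\Lambda\otimes D$, so it is finite over $\cH(G_R/R)$. The inflation map from
$\Ext_{\bar\Lambda}^{>0}(k,k)$ has nilpotent image, and classes of positive degree
inflated from $G_R/R$ vanish on $V_R$. So the maximal ideals of $\Gamma(k\otimes U)$
over $\lambda$ contain the graded radical of $\Gamma(U)$. Restriction to $R$ then
shows that they are exactly the maximal ideals over $(\lambda,0)$.

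Consequently, if $U$ is indecomposable, then $k\otimes U$ has a local endomorphism
ring in $\cD_\lambda$, and determines $U$ up to shift. By the Krull--Schmidt theorem we
can discard summands of the complex $U$ of Step 3 so that $X\sim_\lambda k\otimes U$.
The complexes obtained from two points of $V_R^\circ$ are related by $\sim_\mu$ for
general $\mu\in V_R$, so they have the same summands up to shift. Hence one $U$
serves for all $\lambda$. Let $Y\loc R$ be $k\otimes U$, regarded as a complex over
$\bar\Lambda\otimes D$.

\smallskip
\emph{Step 5: admissibility.}
The algebra $\Gamma(k\otimes U)$ is of type $r$ at $(\lambda,0)$. Applying
\eqref{eq:type} to $\Lambda$ and then to $\bar\Lambda$ gives (A1). The function
$\delta$ is well defined on isomorphism classes in $\cD_\lambda$, and there each
summand of $X$ is a sum of shifts of summands of $k\otimes U$. This gives (A3).

For (A2), let $T$ be a simple $D$-module. The module $k\otimes T$ is a summand of the
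restriction of its induction to $G$. By \rf{quillen}(ii), only the $b$-part of the
induced module contributes to the $e_R$-part at $\lambda$. So in $\cD_\lambda$ the
object $k\otimes T$ lies in the thick subcategory generated by $X$, and hence in that
generated by $k\otimes U$.

Form maps $T=T_0\to T_1\to T_2\to\cdots$ in $\Db(D)$, where $T_{l+1}$ is the cone of a
map from a finite sum of shifts of $U$ to $T_l$ that is surjective on $\Ext^*(U,-)$.
By the K\"unneth formula the maps $k\otimes T_l\to k\otimes T_{l+1}$ induce zero on
$\Ext^*(k\otimes U,-)$. By the ghost lemma, some composite $\varphi\colon T\to T_l$ has
$1\otimes\varphi=0$ in $\cD_\lambda$. By the description of the ideals over $\lambda$ in
Step 4, this forces $\varphi=0$. So $T$ lies in the thick subcategory generated by
$U$, and (A2) follows.
\end{proof}

\begin{Notation}\label{iterate}
Let $Q<R\leqslant P$ with $R/Q$ elementary abelian, and let $C'/Q$ be the centraliser
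of $R/Q$ in $G_Q/Q$. Then $G_R$ is normal in $C'$ with $p$-power index. It is the
stabiliser of $e_R$ in $C'$, since the fusion system induces a $p'$-group of
automorphisms on $R$. So the Brauer pair of $\bar A_Q$ at $R/Q$ is given by the block
of $C'/Q$ induced from the block $e_R$ of $G_R/Q$. The resulting Morita equivalence
preserves $\delta$, and preserves vanishing at the points of $V_{R/Q}$. Thus
\rf{slash} attaches to a stably admissible $Y'\in\Db(\bar A_Q)$ an admissible
$Y'\loc{R/Q}\in\Db(\bar A_R)$.

From now on we identify two such complexes if they have the same indecomposable
summands up to shift.
\end{Notation}

\begin{Lemma}\label{transitive}
Suppose that for all blocks with abelian defect groups of order less than $|P|$,
every admissible complex is identified with the sum of a simple-minded collection.
Let $Y\in\Db(A)$ be stably admissible. Then there are unique complexes
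$Y\loc Q\in\Db(\bar A_Q)$, for $Q\leqslant P$, such that $Y\loc1=Y$ and
\[ Y\loc R=Y\loc Q\loc{R/Q}\quad\text{whenever $R/Q\neq1$ is elementary abelian}. \]
They are admissible for $Q\ne1$, and are permuted by conjugation by $H$.
\end{Lemma}

\begin{proof}
Let $R\ne1$ be elementary abelian. By the hypothesis and \rf{smc}(iii), every
admissible $Y'\in\Db(\bar A_R)$ has the form $k\otimes U'$. So by Step 4 above,
$Y\loc R$ is the only admissible $Y'$ with $Y'\sim_\lambda e_RY$ for some
$\lambda\in V_R^\circ$.

Let $1<Q<R$. By openness, $e_QY\sim_\lambda Y\loc Q$ for general $\lambda\in V_R$. Such
a point lies in $V_R^\circ$ and maps into $V_{R/Q}^\circ$. Restricting to $G_R$ and
using \rf{quillen}(ii), we obtain
\[ e_RY\sim_\lambda e_RY\loc Q\sim_\lambda Y\loc Q\loc{R/Q} .\]
Hence $Y\loc Q\loc{R/Q}=Y\loc R$. The same argument applies to each of the blocks
$\bar A_{Q}$ in place of $A$.

Now define $Y\loc Q$, for arbitrary $Q$, along a composition series of $Q$. Any two
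composition series are connected by changes of one term, each within a section
$C_p\times C_p$. So the definition is independent of the series and has the stated
property. The last assertion follows from uniqueness.
\end{proof}

\section{Images of simples}\label{images}

We call $N\in\Db(B)$ \emph{locally semisimple} if
$N{\downarrow}_{H_R}\sim_\lambda B_R/J(B_R)$ for all elementary abelian subgroups
$1\ne R\leqslant P$ and all $\lambda\in V_R^\circ$.

\begin{Proposition}\label{core}
Let $P\neq1$, and let $Z$ be a complex of $(A,B)$-bimodules, projective on both sides,
that induces a stable equivalence. Let $Y\in\Db(A)$ be admissible, and suppose that
$N=Z^*\otimes_AY$ is locally semisimple. Then the indecomposable summands of $Y$ are,
up to shift, the members of a simple-minded collection $(Y_\psi)$, indexed by the
simple $B$-modules $\psi$, such that $Z^*\otimes_AY_\psi\cong\psi$ in the stable
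category.
\end{Proposition}

\begin{proof}
We replace $B$ by $k_\alpha[P\rtimes E]$ and write $H^*(P,k)=S\otimes\bigwedge W$ as in
\rf{example}. The map $\Gamma=\Gamma(Y)\to\Gamma(N)=\Ext^*_P(N,N)^E$ has
finite-dimensional kernel and cokernel. It is injective, as $\Gamma$ is
Cohen--Macaulay of positive dimension. Note that a family with the $\Hom$-conditions
of a simple-minded collection generates a triangulated subcategory closed under
summands. So (A2) is enough for generation.

\smallskip
\emph{Case $r\geqslant2$.}
Let $\mathcal U=V_P\setminus\{0\}$, and let $\mathcal M$ be the sheaf on $\mathcal U$
defined by $H^*(P,N)$. It is graded and carries an $\alpha$-twisted action of $E$. As
$N$ is locally semisimple, $\mathcal M$ is locally free over
$\cO_{\mathcal U}\otimes\bigwedge W$, and its endomorphism sheaf is the sheaf of
$\Ext^*_P(N,N)$. Put $\cV=\mathcal M/W\mathcal M$.

A point $\lambda\in V_R^\circ$ has stabiliser $E_R$, and the fibre of $\cV$ at $\lambda$
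contains every simple $k_\alpha E_R$-module. So $\cV$ is locally a projective
generator for the twisted equivariant coherent sheaves. Hence the $j$-th power of the
nilradical of the sheaf of $\Gamma$ is the $E$-invariant part of the ideal generated
by $\bigwedge^jW$. By (T1) and (T2) all the layers $\fn^j/\fn^{j+1}$ have depth at
least two, so they are the global sections of their sheaves:
\begin{equation}\label{eq:layers}
\fn^j/\fn^{j+1}=\Hom_{\mathcal U}\bigl(\cV,\cV\otimes{\textstyle\bigwedge^j}W\bigr)^E .
\end{equation}

Since $\fn/\fn^2$ is projective over $\Sigma=\End_{\mathcal U}(\cV)^E$, the sheaf
$\cV\otimes W$ is a summand of a sum of shifts of $\cV$. As $W$ is a faithful
$kE$-module, the same holds for $\cV\otimes kE$. Therefore
\[\End_{\mathcal U}(\cV)=\Hom_{\mathcal U}(\cV,\cV\otimes kE)^E\]
is projective over $\Sigma$. So it is maximal Cohen--Macaulay, and hence free over
$S$. A reflexive module over a regular local ring is free if its endomorphism ring
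is free \cite[Theorem 4.4]{AG}. Thus $\cV$ is a sum of shifts of sheaves
$\cO_{\mathcal U}\otimes\psi$. Every $\psi$ occurs, since every $\psi$ occurs in
$\cV\otimes kE$.

Idempotents lift from $\Sigma$ to $\Gamma$. So the indecomposable summands of $Y$ are,
up to shift, complexes $Y_\psi$ whose associated bundle is
$\cO_{\mathcal U}\otimes\psi$, generated in degree zero. By \eqref{eq:layers} they form
a simple-minded collection.

Let $N_\psi=Z^*\otimes_AY_\psi$. Its sheaf $\mathcal M_\psi$ is filtered by the sheaves
$\cO_{\mathcal U}\otimes\bigwedge^jW\otimes\psi$, generated in degree $j$. So
$H^s(\mathcal U,\mathcal M_\psi)=0$ for $s\neq0,r-1$, and
$H^{r-1}(\mathcal U,\mathcal M_\psi)$ lies in degrees at most $-r$. Greenlees' spectral
sequence \cite{Greenlees}
\[H^s(\mathcal U,\mathcal M_\psi)_t\Longrightarrow\hat H^{s+t}(P,N_\psi)\]
now gives $\hat H^0(P,N_\psi)\cong H^0(\mathcal U,\mathcal M_\psi)_0\cong\psi$. This
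provides a stable $B$-homomorphism $\psi\to N_\psi$ that is an isomorphism modulo $W$
on the sheaves. Its cone vanishes on $\mathcal U$, so it is a stable isomorphism.

\smallskip
\emph{Case $r=1$.}
Put $d=|E|$ and fix a simple $B$-module $\psi_0$. The simple $B$-modules are the
$\psi_0[-2i]$ for $1\leqslant i\leqslant d$, in the stable category, and $N$ is stably a
sum of shifts of $\psi_0$. The Tate algebra of $\psi_0$ is
$k[w^{\pm1}]\otimes\bigwedge(\epsilon)$, with $\deg w=2d$ and $\deg\epsilon=-1$. So
$\Gamma$ embeds in a graded matrix ring over this algebra. By (T1), $\Sigma$ is a
graded hereditary order in a graded matrix ring over $k[w^{\pm1}]$.

The graded lattices in a graded simple module over such an order form a periodic
chain. Hence the indecomposable summands of $Y$ are, up to shift, $s$ complexes
$Y_1,\dots,Y_s$ with the following properties. Put $Y_{i+s}=Y_i[2d]$. Each
$Z^*\otimes_AY_i$ is stably isomorphic to $\psi_0$, and $\Hom(Y_i,Y_j)$ is $k$ for
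$i\leqslant j$ and zero otherwise. As $A$ is symmetric and $\Gamma$ embeds in the Tate
algebra, there are exact sequences
\[0\to\Hom(Y_i,Y_j[-1])\to\widehat{\Ext}{}^{-1}(Y_i,Y_j)\to\Hom(Y_j,Y_i)^*\to0 .\]
So $\Hom(Y_i,Y_j[-1])$ is $k$ for $i<j$ and zero otherwise. This describes all of
$\Gamma$. In particular $\fn$ permutes the $s$ graded simple $\Sigma$-modules
cyclically, up to shift. By (T3), $p$ does not divide $s$.

The cone $F_i$ of a non-zero map $Y_i\to Y_{i+1}$ is perfect. For the Euler form we get
$\chi(F_i,Y_j)=\delta_{j,i+1}-\delta_{j,i}$, with indices modulo $s$. So the Gram matrix
of $F_1,\dots,F_{s-1}$ is the Cartan matrix of type $A_{s-1}$, which has determinant
$s$. The Cartan matrix of the cyclic block $A$ has size $d$ and determinant $|P|$.
Hence $s-1\leqslant d$, and equality would imply that $|P|$ divides $s$. Thus
$s\leqslant d$.

It follows from the description of $\Gamma$ that the complexes $Y_i[-2i]$, for
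$1\leqslant i\leqslant s$, form a simple-minded collection. Hence $s=d$, and their
images are the simple $B$-modules.
\end{proof}

\section{Gluing splendid complexes}\label{glue}

\begin{Notation}\label{setting}
In this section $Q<P$, and $Z$ is a splendid complex of $(A,B)$-bimodules. We assume
that $Z(\Delta R)\simeq X_R$ for all $Q<R\leqslant P$, where $X_R$ is a Rickard complex of
$(A_R,B_R)$-bimodules. Put
\[
\mathbb G=G\times H,\qquad C=C_{\mathbb G}(\Delta Q)=G_Q\times H_Q,\qquad
N=N_{\mathbb G}(\Delta Q)=C\cdot\Delta N_H(Q).
\]
Then $N/C$ is a $p'$-group. Every subgroup that contains $\Delta Q$ and is conjugate
into $\Delta P$ is conjugate under $G_Q\times1$ to some $\Delta R$ with
$Q\leqslant R\leqslant P$.

Put $\tilde Z=e_QZ(\Delta Q)$ and $\bar Z=\tilde Z\otimes_{kQ}k$. For complexes on which
$\Delta Q$ acts trivially, \emph{perfect} refers to the quotient group by $\Delta Q$.
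\end{Notation}

\begin{Lemma}[Rouquier, Linckelmann]\label{stable}
The complex $(1-e_Q)Z(\Delta Q)$ and the cones of the unit and counit of $\tilde Z$ are
homotopy equivalent to perfect complexes. So $\bar Z$ induces a stable equivalence
between $\bar A_Q$ and $\bar B_Q$.
\end{Lemma}

\begin{proof}
We recall the argument of \cite[Theorem 5.6]{Rouquier} and
\cite[Appendix A]{Linckelmann2009}. By Bouc's criterion it suffices to show that the
Brauer constructions at subgroups properly containing $\Delta Q$ are contractible. For
the first complex this follows from $\Br_R(e_Q)e_R=e_R$.

The Brauer construction of a tensor product at the graph of an injective map $\varphi$
is a direct sum of tensor products of Brauer constructions. The sum runs over the
conjugacy classes of factorisations of $\varphi$ through the middle group \cite{BD}.
For $\tilde Z^*\otimes\tilde Z$, a non-contractible term occurs only if $\varphi$ lies in
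the fusion system of $A_Q$, that is, only if $\varphi$ is induced by $H_Q$. We may then
assume that the graph is $\Delta R$. There is one such term, and the unit becomes the
unit of $X_R$.

For $\tilde Z\otimes\tilde Z^*$ we may likewise assume that the graph is the diagonal of
a $p$-subgroup. There is one non-contractible term for each Brauer pair of $A_Q$ over
that subgroup, and on it the counit is conjugate to the counit of some $X_R$.
\end{proof}

\begin{Lemma}\label{compare}
Let $Y'\in\Db(\bar A_Q)$, let $R/Q\neq1$ be elementary abelian, and let
$\lambda\in V_{R/Q}^\circ$. Then as complexes for $H_R/Q$ we have
\[ \bar Z^*\otimes_{\bar A_Q}Y'\ \sim_\lambda\ X_R^*\otimes_{A_R}e_RY' .\]
The functor $X_R^*\otimes_{A_R}-$ preserves the relation $\sim_\lambda$.
\end{Lemma}

\begin{proof}
Consider the complex $W=\tilde Z\otimes_{B_R}X_R^*$ of $k[G_Q\times G_R]$-modules. Its
terms are summands of sums of modules $kG_Q\otimes_{kT}kG_R$ with
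$Q\leqslant T\leqslant P$. Since $R$ is central in $G_R$, each vertex contains at most one
conjugate of $\Delta R$. As $\Delta R$ acts trivially on $X_R^*$, whose terms are
projective over $B_R$, we have
\[W(\Delta R)=\tilde Z(\Delta R)\otimes_{B_R}X_R^*\simeq A_R .\]
By \rf{minimal}, $W$ is connected to $kG_Qe_R$ by maps whose cones involve only
subgroups $T$ not containing $R$. Dualise, and tensor with $Y'$. The cones become
complexes for $G_R/Q$ that vanish at $\lambda$. So
$X_R\otimes_{B_R}\bar Z^*\otimes_{\bar A_Q}Y'\sim_\lambda e_RY'$.

The functor $X_R^*\otimes_{A_R}-$ is built from summands of functors that restrict to a
subgroup of $P$ and then induce. Since $R/Q$ is central in $G_R/Q$ and in $H_R/Q$, it
preserves vanishing at $\lambda$. Applying it gives the result.
\end{proof}

\begin{Lemma}[Okuyama, Rickard]\label{lift}
Let $(Y_\psi)$ be a simple-minded collection in $\Db(\bar A_Q)$, indexed by the simple
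$\bar B_Q$-modules, with $\bar Z^*\otimes Y_\psi\cong\psi$ in the stable category. Then
there is a Rickard complex $X$ of $(A_Q,B_Q)$-bimodules, obtained from $\tilde Z$ by
forming cones with perfect complexes, such that $X\otimes_{B_Q}\psi\cong Y_\psi$.

If $N_H(Q)$ permutes the $Y_\psi$ up to shift, then ${}^nX\simeq X$ for all $n\in N$.
\end{Lemma}

\begin{proof}
By \rf{smc}(i) the collection comes from a tilting complex over $\bar A_Q$. By
\cite{Rickard1991b} this lifts to a tilting complex over the free $kQ$-algebra $A_Q$.
Its endomorphism algebra $A'$ is free over $kQ$, and reduces to the endomorphism
algebra of the original complex. Let $T$ be a corresponding two-sided tilting complex
over $kQ$, see \cite{Rickard1991a}.

The algebra $A'\otimes_{kQ}B_Q^{\mathrm{op}}$ is self-injective. So
$T^{-1}\otimes\tilde Z$ is isomorphic, modulo perfect complexes, to a bimodule $M$ that
is projective on both sides and has no projective summand. Its reduction
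$M\otimes_{kQ}k$ has no projective summand either, because such a summand would lift.
The reduction induces a stable equivalence of Morita type taking simple modules to
simple modules. It is invertible by \cite[Theorem 2.1]{Linckelmann1996}, and so $M$ is
invertible by Nakayama's lemma.

Thus $\tilde Z$ is isomorphic modulo perfect complexes to the tilting complex
$T\otimes M$. Morphisms from or to a perfect complex in the derived category are chain
maps. So two cones with perfect complexes turn $\tilde Z$ into a complex $X$
quasi-isomorphic to $T\otimes M$. The cones of the unit and counit of $X$ are acyclic,
and are homotopy equivalent to perfect complexes by \rf{stable}. Hence they are
contractible.

Let $n\in N$ and $W=X^*\otimes{}^nX$. This complex takes simple modules to shifts of
simple modules. By \rf{smc}(ii) it is quasi-isomorphic to a shifted invertible
bimodule. The shift is zero, as $X$ and ${}^nX$ have homology in the same degrees. Also
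${}^n\tilde Z\cong\tilde Z$, so $W\cong B_Q$ modulo perfect complexes. By the proof of
\rf{minimal}, a minimal form of $W$ has projective terms apart from one summand $B_Q$
in degree zero. Its homology is an indecomposable non-projective module in degree zero,
and projective modules are injective. Hence $W\simeq B_Q$.
\end{proof}

\begin{Lemma}\label{step}
Let $X$ be as in \rf{lift}, with ${}^nX\simeq X$ for all $n\in N$. Then there is a splendid
complex $Z'$ with $Z'(\Delta Q)\simeq X$, obtained from $Z$ by forming cones with complexes
of relatively $\Delta Q$-projective $p$-permutation bimodules.
\end{Lemma}

\begin{proof}
Put $S=\Delta Q$. For the groups $C$ and $N$, let $\cB_0\subseteq\cB$ be the classes of
$p$-permutation modules whose Brauer construction at $S$ is zero, respectively
projective modulo $S$. Let $\mathcal Q_0$ and $\mathcal Q$ be the Verdier quotients of
the homotopy category of $p$-permutation modules by $\Kb(\cB_0)$ and $\Kb(\cB)$.

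The functors $X\otimes-$ and $X^*\otimes-$ commute with the Brauer construction at $S$,
and they preserve $\cB$. By \rf{stable}, $(X^*\otimes Z)(S)=X^*\otimes\tilde Z$ is
isomorphic to $B_Q$ modulo perfect complexes. So by \rf{minimal} we have
$X^*\otimes Z\cong B_Q$ in the quotient by $\Kb(\cB)$. Together with the first assertion
of \rf{stable}, this gives $Z{\downarrow}_C\cong X$ in $\mathcal Q$. By the last assertion
of \rf{minimal}, every endomorphism of $X$ in $\mathcal Q$ is a chain map.

We next extend $X$ to $N$. By adjunction and the invariance of $X$, every endomorphism of
$\Ind_C^NX$ in $\mathcal Q$ is a chain map too. As $|N:C|$ is prime to $p$, the complex
$Z{\downarrow}_N$ is a summand of $\Ind_C^NX$ in $\mathcal Q$. Lifting the idempotent gives
a summand $X'$ of $\Ind_C^NX$ with $X'\cong Z{\downarrow}_N$ in $\mathcal Q$. The restriction
of $X'$ to $C$ is a sum of copies of $X$. There is exactly one copy, because $X$ has a local
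endomorphism ring and is non-zero in $\mathcal Q$.

We claim the following. Given $F\in\Kb(\cB)$ and a morphism $Z{\downarrow}_N\to F$ in
$\mathcal Q_0$, there is a complex $Z_1$, obtained from $Z$ by adding relatively
$S$-projective terms, whose restriction to $N$ is the fibre of this morphism in
$\mathcal Q_0$.

After changing $F$ we may assume that the morphism is a chain map. Let $I$ be an injective
resolution of $k$ over $N/S$. The terms of $F\otimes I$ are relatively $S$-projective. The
map $F\to F\otimes I$ becomes a homotopy equivalence under the Brauer construction at $S$,
since $F(S)$ is perfect. So in a minimal form of $F\otimes I$ the terms of high degree lie
in $\cB_0$. Discarding them, we obtain a bounded complex $F_1$ with relatively
$S$-projective terms and a map $F\to F_1$ that is an isomorphism in $\mathcal Q_0$. Let
$Z_1$ be the fibre of the adjoint map $Z\to\Ind_N^{\mathbb G}F_1$. By Mackey's formula the
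restriction of $\Ind_N^{\mathbb G}F_1$ to $N$ is $F_1$ plus a complex in $\Kb(\cB_0)$. This
proves the claim. The dual statement, for cones of morphisms $F\to Z{\downarrow}_N$,
follows by duality.

The isomorphism $Z{\downarrow}_N\cong X'$ in $\mathcal Q$ is given by maps
$Z{\downarrow}_N\leftarrow W\to X'$ with cones in $\Kb(\cB)$. Applying the claim and then its
dual, we obtain $Z'$ with $Z'{\downarrow}_N\cong X'$ in $\mathcal Q_0$. Hence
$Z'(S)\simeq X'$. Finally, replace $Z'$ by $bZ'e$.
\end{proof}

\section{Proof of main results}\label{proof}

\begin{Proposition}\label{induction}
Let $Y\in\Db(A)$ be stably admissible, and let $P\ne1$.
\begin{enumerate}
\item[(i)] There is a splendid complex $Z$ inducing a stable equivalence, such that
$Z^*\otimes_AY$ is locally semisimple, and $Z(\Delta Q)$ is homotopy equivalent to a
Rickard complex of $(A_Q,B_Q)$-bimodules for all $1\neq Q\leqslant P$.
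\item[(ii)] If $Y$ is admissible, then $Z$ can be chosen to be a Rickard complex such that
the complexes $Z\otimes_B\psi$, with $\psi$ simple, are the indecomposable summands of $Y$
up to shift.
\end{enumerate}
\end{Proposition}

\begin{proof}
We argue by induction on $|P|$. By (ii) for smaller defect groups, and trivially for defect
zero, the hypothesis of \rf{transitive} holds. So the complexes $Y\loc Q$ are defined. We
arrange the following property for the subgroups $Q$ of $P$, in decreasing order of size
and one $H$-conjugacy class at a time.
\begin{quote}
$(*_Q)$ We have $Z(\Delta Q)\simeq X_Q$ for a Rickard complex $X_Q$ of $(A_Q,B_Q)$-bimodules
that takes the simple modules to the indecomposable summands of $Y\loc Q$, up to shift.
\end{quote}
By \rf{transitive} this property is invariant under $H$-conjugation. For $Q=P$ it holds with
$Z=b\,kG\,e$, since then $Z(\Delta P)=A_P=B_P$, and $\bar A_P$ has defect zero.

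Let $Q<P$, and suppose that $(*_R)$ holds for all larger subgroups $R$. We are in the setting
of \rf{setting}, and $\bar Z$ induces a stable equivalence by \rf{stable}. Let $R/Q\neq1$ be
elementary abelian and $\lambda\in V_{R/Q}^\circ$. By \rf{compare}, \rf{slash} and
\rf{transitive},
\[
\bar Z^*\otimes Y\loc Q\ \sim_\lambda\ X_R^*\otimes e_RY\loc Q\ \sim_\lambda\
X_R^*\otimes Y\loc R\ \sim_\lambda\ B_R/J(B_R).
\]
So $\bar Z^*\otimes Y\loc Q$ is locally semisimple. For $Q=1$ this proves (i).

Suppose that $Y\loc Q$ is admissible, which is automatic for $Q\neq1$. Then \rf{core} applies
to $\bar A_Q$ and $\bar B_Q$, and provides a collection as in \rf{lift}. By \rf{transitive} the
group $N_H(Q)$ permutes its members up to shift. So \rf{lift} and \rf{step} give a new complex
$Z$ satisfying $(*_Q)$. The terms added are relatively $\Delta Q$-projective, so the Brauer
constructions at the subgroups already treated do not change. For $Q=1$ this proves (ii).
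\end{proof}

\noindent{\bf Proof of \ref{Precise}.}
(i) Let $T$ be the tilting complex and $Y=T\otimes_BB/J(B)$. This is admissible by
\rf{example}. Let $Z$ be as in \rf{induction}(ii). Then $Z^*\otimes_AT$ takes simple modules
to shifts of simple modules. By \rf{smc}(ii) it is quasi-isomorphic to a shifted invertible
bimodule. Absorb the shift into $Z$.

(ii) Let $M$ be the bimodule and $Y=M\otimes_BB/J(B)$. This is stably admissible by
\rf{example}. Let $Z$ be as in \rf{induction}(i). Apply \rf{core} with $B$ in place of $A$, with
$M^*\otimes_AZ$ in place of $Z$, and with the admissible module $B/J(B)$. By \rf{smc}(ii), a
shift of $Z^*\otimes_AM$ takes simple modules to simple modules in the stable category. By
\cite[Theorem 2.1]{Linckelmann1996} it is stably isomorphic to an invertible bimodule. Absorb
the shift into $Z$.
\hfill$\square$

\medskip
\noindent{\bf Proof of \ref{Main}.}
The case of defect zero is trivial. Otherwise $A$ and $B$ are derived equivalent, so there is
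a two-sided tilting complex by \cite{Rickard1991a}. By \rf{Precise}(i) there is a splendid
Rickard complex over $k$. It lifts to a splendid Rickard complex over $\cO$ by
\cite[Theorem 5.2]{Rickard1996}, and we compose it with the Fong--Reynolds equivalence. For the
last assertion, a derived equivalence over $\cO$ induces one over $k$.
\hfill$\square$

\medskip
\noindent{\bf Proof of \ref{Cor}.}
(i) Every Brauer pair is conjugate to some $(Q,e_Q)$. The algebra $B_Q$ is the Fong--Reynolds
correspondent of the Brauer correspondent of $A_Q$. These blocks are derived equivalent by
\rf{Precise}, so \rf{Main} applies to $A_Q$. A splendid Rickard complex with these Brauer
constructions induces an isotypy, see \cite{Harris} and \cite[Chapter 9]{LinckelmannBook}.

(ii) Brou\'e's conjecture holds for these blocks over $k$ by \cite{BK,ELV,KL1}. Now apply
\rf{Main}.
\hfill$\square$

\end{document}
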